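\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\dv}{\mathop{\rm div}\nolimits}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\F}{{\cal F}}
\newcommand{\A}{{\cal A}}
\newcommand{\Lm}{\Lambda}
\newcommand{\lm}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\dl}{\delta}
\newcommand{\vep}{\varepsilon}

\begin{document}
\title{{\bf Classical Solutions of Nonconvex Fully Nonlinear Elliptic Equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract.} We prove interior $C^{2,\al}$ regularity for a class of
equations given by an arbitrary monotone relation between a convex and a
concave operator. In particular, Nirenberg's two-dimensional theorem holds
for all uniformly elliptic Hessian equations in complex dimension two, and
for all uniformly elliptic equations $F(\sigma_1,\sigma_2)=0$ in every
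dimension.

\section{Introduction}

This paper concerns the interior regularity of viscosity solutions of
$$F(D^2u)=0\leqno(1)$$
in a domain of $\R^n$, $n\ge2$. The function $F$ is defined on the space $Q$
of symmetric $n\times n$ matrices, which carries the inner product
$a\cdot b=\tr(ab)$ and the corresponding norm $|M|$. We call $F$
{\it $\Lm$-elliptic\/} if
$$\Lm^{-1}\tr N\le F(M+N)-F(M)\le\Lm\tr N
\quad\hbox{for all }M,N\in Q,\ N\ge0 .\leqno(2)$$
On a smooth bounded domain $\Omega$, the Dirichlet problem
$$F(D^2u)=0\ \hbox{ in }\Omega,\qquad u=\varphi\ \hbox{ on }\partial\Omega
\leqno(3)$$
has exactly one viscosity solution for each continuous $\varphi$, see [CC],
[CIL]. One would like to know for which $F$ this solution is always
{\it classical\/}, that is, of class $C^2$.

It is classical if $n=2$, by the theorem of Nirenberg [N], and if $F$ is
convex or concave, by the theorem of Evans [E] and Krylov [K]. In both cases
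the $C^{2,\al}$ estimate depends only on $n$ and $\Lm$. Nadirashvili and
Vl\u adu\c t [NV] showed that some restriction is necessary: a cubic form
on $\R^{12}$ divided by $|x|$ solves an equation (1). With Tkachev [NTV] they
found such an example in $\R^5$ for a {\it Hessian\/} equation, that is, one
involving only the eigenvalues of $D^2u$. Further examples are given in
[Ch1], [Ch2], and [BOS] gives one for the special Lagrangian equation in
$\R^5$.

Much less is known on the positive side. Apart from perturbations of the two
classical cases, the main result for viscosity solutions is that of Cabr\'e
and Caffarelli [CaC], where $F$ is the minimum of a convex and a concave
operator. Caffarelli and Yuan [CY] treated level sets whose sections of
constant trace are strictly convex, under an additional angle condition.
Collins [Co], following Streets and Warren [SW], treated sums of a convex and
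a (weakly) concave operator. The results of [CY], [SW], [Co] are a priori
estimates for smooth operators and smooth solutions, in terms of a bound for
$D^2u$. Chu [Ch1] has a criterion of another kind, which restricts the
solution instead of the operator.

Let $A$ be a convex and $B$ a concave $\Lm$-elliptic operator, and put
$W=A-B$. We consider the equation
$$h\bigl(A(D^2u),B(D^2u)\bigr)=0,$$
where $h$ is continuous and nondecreasing in each variable, and
$t\mapsto h(s+t,r+t)$ increases strictly from $-\infty$ to $\infty$. The zero
set of such an $h$ is a curve $s=p(s-r)$, with $p$ nondecreasing and
$1$-Lipschitz. The equation therefore has the same viscosity solutions as (1)
with the $\Lm$-elliptic operator
$$F=A-p(A-B),\qquad 0\le p'\le1 .\leqno(4)$$
Our main result puts no further condition on $p$. Its slope may oscillate at
every scale, so the level sets of $F$ can have unbounded curvature of both
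signs.

\medskip
{\bf Theorem 1.} {\it Suppose that $W\ge0$ and that $W^2-\Lm|M|^2$ is
concave. Let $F$ be given by $(4)$. Then every bounded viscosity solution of
$(1)$ in the unit ball $B_1$ is classical, and
$$\|u\|_{C^{2,\al}(B_{1/2})}\le C\sup_{B_1}|u|,\leqno(5)$$
where $\al>0$ and $C$ depend only on $n$ and $\Lm$.}
\medskip

The hypothesis holds, for example, if $W$ is a seminorm of class $C^2$
outside its kernel and $\Lm$ is large enough. Theorem 1 has the following
consequence, in which no convexity or smoothness is assumed. We write
$\sigma_k$ for the $k$-th elementary symmetric function of the eigenvalues.

\medskip
{\bf Corollary 1.} {\it Let $F$ be $\Lm$-elliptic, and suppose that one of
the following holds.

$1)$. $\R^n=\C^2$, and $F(D^2u)$ depends only on the eigenvalues of the
complex Hessian $(u_{j\bar k})$.

$2)$. $n$ is arbitrary, and $F(D^2u)$ depends only on $\sigma_1(D^2u)$ and
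$\sigma_2(D^2u)$.

\noindent Then all viscosity solutions of $(1)$ satisfy $(5)$. In
particular, problem $(3)$ has a classical solution for every continuous
$\varphi$.}
\medskip

Thus Nirenberg's theorem for Hessian equations survives in complex dimension
two, whereas by [NTV] it fails in complex dimension five (Remark 1 below).
Also, in any dimension, a Hessian equation with a nonclassical solution must
involve an invariant of degree at least three. The first statement extends
to equations with H\"older data on Hermitian surfaces (Remark 2).

When $p$ is affine, the method allows $A$ and $B$ to have corners inside
$\{W>0\}$.

\medskip
{\bf Theorem 2.} {\it Suppose that $W\ge0$ and that $p$ is affine. Suppose
also that whenever $W(M_0)>0$, at least one of $A$, $B$ is of class $C^{1,1}$
in the ball $|M-M_0|\le W(M_0)/\Lm$, with Hessian of norm at most
$\Lm/W(M_0)$ there. Then the conclusion of Theorem $1$ holds.}
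\medskip

{\bf Corollary 2.} {\it Viscosity solutions of the following Isaacs equations
are locally $C^{2,\al}$:
$$\Delta u+\max(u_{11},0)+\min(u_{22},0)=0\quad\hbox{in }\R^n,$$
$$c_1\lm_1+c_2\lm_2+c_3\lm_3=0\quad\hbox{in }\R^3,$$
where $\lm_1\ge\lm_2\ge\lm_3$ are the eigenvalues of $D^2u$, the constants
$c_i$ are positive, and $c_2<c_1+c_3$.}
\medskip

The proof studies the single function $w=W(D^2u)$. It starts from a
cancellation of fourth derivatives which is due to Collins [Co], see also
[SW]. In nondivergence form the resulting inequality contains $p''$, over
which we have no control. The new step is to pass to divergence form, where
$p''$ disappears. The convexity of $A$ and the concavity of $B$ pay for the
derivatives of the coefficients, and a power of $w$ becomes a subsolution.
The use of the weak Harnack inequality to compare $u$ with solutions of a
convex equation follows the ideas of [CaC], and Lemma 2 is an instance of
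Caffarelli's compactness method [CC].

The scope of the results should be stated plainly. They do not decide the
regularity problem for a general $F$ in $\R^3$ or $\R^4$. We also do not know
whether part 1 of Corollary 1 holds for all functions of the complex Hessian
in $\C^2$, without unitary invariance, or whether the condition $W\ge0$ can
be dropped.

\section{The Decay Problem}

\subsection{}

For a bounded function $u$ on $B_r$ set
$$E(u,r)=r^{-2}\min_P\ \sup_{B_r}|u-P|,$$
where $P$ ranges over the polynomials of degree at most two. We say that an
operator $F$ is {\it $(C_0,\al_0)$-regular\/} if for every constant $c$ and
every bounded viscosity solution of $F(D^2u)=c$ in $B_1$,
$$E(u,r)\le C_0r^{\al_0}E(u,1),\qquad0<r\le1 .\leqno(6)$$
Here $0<\al_0<1$. By translation and the scaling $u(Rx)/R^2$, the
corresponding inequality then holds in every ball. Campanato's criterion and
interpolation turn it into (5). If $F$ is $(C_0,\al_0)$-regular, then so is
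$M\mapsto e^{-1}F(M_0+eM)+c$ for all $M_0\in Q$, $e>0$, $c\in\R$.

Let $\F$ be a family of smooth $\Lm$-elliptic operators. We say that $\F$
{\it has property\/} (D) if the following two conditions hold.

\medskip\noindent
(D) 1). {\it If $F\in\F$, $0\le t\le1$ and $c\in\R$, then
$(1-t)\tr+\,tF+c\in\F$.}

2). {\it There is $\rho\in(0,1/4]$ such that for every $F\in\F$ and every
bounded smooth solution of $(1)$ in $B_1$, one has $E(u,r)\le E(u,1)/2$ for
some $r\in[\rho,1/2]$.}

\medskip
Only smooth solutions appear in (D). The following lemma passes to viscosity
solutions.

\medskip\noindent
{\bf Main Lemma.} {\it If $\F$ has property {\rm(D)}, then every operator in
$\F$, and every uniform limit of such operators, is $(C_0,\al_0)$-regular,
with $C_0$ and $\al_0$ depending only on $\rho$.}

\subsection{}

We use the standard theory of viscosity solutions of (1) from [CC], [CIL]:
solvability of the Dirichlet problem in a ball, comparison, stability under
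locally uniform limits, equicontinuity in the interior and up to the
boundary, and the Alexandrov--Bakelman--Pucci estimate. Note that a
$\Lm$-elliptic operator is Lipschitz with constant $L=\Lm\sqrt n$.

\medskip
{\bf Lemma 1.} {\it Let $u$ be a bounded viscosity solution of $(1)$ in $B_1$
and put $e=4E(u,1)$. There is a polynomial $P$ of degree at most two with
$$F(D^2P)=0,\qquad\sup_{B_1}|u-P|\le e .\leqno(7)$$}

{\it Proof.} Let $P_0$ realize $E=E(u,1)$. We may assume $E>0$. The function
$u-P_0-3E|x|^2$ is at least $-E$ at the origin, and its upper limit at
$\partial B_1$ is at most $-2E$. It therefore has an interior maximum, and
$F(D^2P_0+6EI)\ge0$. In the same way $F(D^2P_0-6EI)\le0$. Hence we can take
$P=P_0+t|x|^2$ with $|t|\le3E$. $\square$

\medskip
The Evans--Krylov theorem [CC, Theorem 6.6] states that viscosity solutions
of a convex or concave equation with $F(0)=0$ satisfy (5). Applying it to
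$u-P$, we see that convex and concave $\Lm$-elliptic operators are regular,
with constants depending only on $n$ and $\Lm$.

\medskip
{\bf Lemma 2.} {\it Given $n,\Lm,C_0,\al_0$, there are $\theta_0\in(0,1/4]$,
$\dl\in(0,1]$ and $R\ge1$ with the following property. Let $F$ and $G$ be
$\Lm$-elliptic, let $G$ be $(C_0,\al_0)$-regular, and let $u,P,e$ be as in
Lemma $1$. If
$$|F(M)-G(M)|\le\dl e\quad\hbox{whenever}\quad|M-D^2P|\le Re,$$
then $E(u,\theta_0)\le E(u,1)/2$.}

\medskip
{\it Proof.} Fix $\theta_0\le1/4$ with $6C_0\theta_0^{\al_0}<1/8$. The case
$e=0$ is trivial. Replace $u$ by $(u-P)/e$ and $F(M)$ by
$e^{-1}F(D^2P+eM)$, and transform $G$ in the same way. Then $P=0$ and $e=1$.

If the lemma is false, there are $F_k,G_k,u_k$ with
$$F_k(0)=0,\quad|u_k|\le1,\quad E(u_k,\theta_0)>1/8,\quad
|F_k-G_k|\le1/k\ \hbox{ on }\{|M|\le k\}.$$
Along a subsequence, $F_k$ and $G_k$ converge locally uniformly to the same
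$\Lm$-elliptic operator $F_\infty$, and $u_k\to u_\infty$ uniformly on
$\overline B_{3/4}$.

Let $v_k$ solve $G_k(D^2v_k)=0$ in $B_{3/4}$ with $v_k=u_k$ on the boundary.
The functions $v_k$ are bounded and equicontinuous on $\overline B_{3/4}$.
Each of their limits solves $F_\infty(D^2v)=0$ with boundary values
$u_\infty$. So does $u_\infty$, and by uniqueness $v_k-u_k\to0$ uniformly.
For large $k$ we have $|v_k|\le2$, hence $E(v_k,3/4)\le4$ and
$$E(v_k,\theta_0)\le4C_0(4\theta_0/3)^{\al_0}\le6C_0\theta_0^{\al_0}<1/8 .$$
Letting $k\to\infty$ gives a contradiction. $\square$

\medskip
{\bf Proof of Main Lemma.} First let $u$ be a bounded smooth solution of
$F(D^2u)=c$, with $F\in\F$. Repeated use of (D) gives radii $r_0=1$,
$r_{k+1}\in[\rho r_k,r_k/2]$, with $E(u,r_k)\le2^{-k}E(u,1)$. If
$r_{k+1}<r\le r_k$, then $E(u,r)\le\rho^{-2}E(u,r_k)$ and $r>\rho^{k+1}$.
This proves (6) for smooth solutions, with
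$$C_0=2\rho^{-2},\qquad\al_0=\log2/\log(1/\rho).$$
Let $\theta_0,\dl,R$ be the constants of Lemma 2 for these $C_0,\al_0$.

Fix $F\in\F$ and put $F_t=(1-t)\tr+\,tF$. Solutions of $F_0=c$ are smooth, so
$F_0$ is $(C_0,\al_0)$-regular. Suppose that $F_t$ is
$(C_0,\al_0)$-regular, and let $s\in[0,1]$, $|s-t|\le\dl/(2LR)$. Let $u$ be a
viscosity solution of $F_s(D^2u)=c$ in $B_1$, and choose $P$ by Lemma 1 for
the operator $F_s-c$. The operators $F_s-c$ and $G=F_t-F_t(D^2P)$ agree at
$D^2P$, and their difference has Lipschitz constant at most $2L|s-t|$. By
Lemma 2,
$$E(u,\theta_0)\le E(u,1)/2 .$$
The same argument applies in every ball inside $B_1$. Iterating it, we find
that $u$ is locally $C^{2,\al'}$ for some $\al'>0$. Since $F_s$ is smooth,
Schauder theory shows that $u$ is smooth. By the first paragraph, $F_s$ is
then $(C_0,\al_0)$-regular, with the original constants. After finitely many
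steps we reach $F_1=F$.

Finally, let $F_k\in\F$ converge uniformly to $F$, and let $F(D^2u)=c$ in
$B_1$. For $r'<1$, let $u_k$ solve $F_k(D^2u_k)=c$ in $B_{r'}$ with $u_k=u$
on the boundary. By comparison, $|u_k-u|\le C\sup|F_k-F|$. Hence the estimate
for $u_k$ in $B_{r'}$ passes to $u$, and we let $r'\to1$. $\square$

\section{Function w}

In this section $A$, $B$ and $p$ are smooth, and $F$ is given by (4). We
write $A'',B'',W''$ for the Hessians on $Q$. Since $A$ is convex and $B$ is
concave,
$$0\le A''\le W'',\qquad0\le-B''\le W'' .\leqno(8)$$
Fix $K\ge1$ and consider three families of such operators.

\medskip
$\F_0$: $A$ and $B$ are affine. No sign condition is put on $W$.

\smallskip
$\F_1$: $W\ge0$ and $W\|W''\|\le K$ on $Q$.

\smallskip
$\F_2$: $W\ge0$ and $p$ is affine. Moreover, whenever $W(M_0)>0$, one of
$\|A''\|$, $\|B''\|$ is at most $K/W(M_0)$ throughout the ball
$|M-M_0|\le W(M_0)/K$.

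\medskip
Each family satisfies (D) 1). Indeed, for $t>0$ the operator
$(1-t)\tr+\,tF+c$ has the form (4) with
$$A_t=(1-t)\tr+\,tA,\qquad B_t=(1-t)\tr+\,tB,\qquad p_t(s)=tp(s/t)-c,$$
and $W_t=tW$, so the defining conditions are preserved. For $t=0$ we take
$A=B=\tr$ and $p=-c$. In what follows, constants depend only on $n,\Lm,K$
unless we say otherwise.

Let $u$ be a bounded smooth solution of (1) in $B_1$. Put $q(s)=s-p(s)$ and
$$w=W(D^2u),\qquad a=\nabla A(D^2u),\qquad b=\nabla B(D^2u),$$
$$\A=p'(w)\,b+q'(w)\,a .$$
The matrix $\A$ is a convex combination of $a$ and $b$, so
$\Lm^{-1}I\le\A\le\Lm I$. Equation (1) says that
$$A(D^2u)=p(w),\qquad B(D^2u)=-q(w).\leqno(9)$$

\medskip
{\bf Proposition 1.}

{\it $1)$. If $F\in\F_0$, then $\dv(\A\nabla w)=0$.

$2)$. If $F\in\F_1$, then $\dv(\A\nabla w^\ga)\ge0$ for an integer
$\ga=\ga(n,\Lm,K)\ge3$.

$3)$. If $F\in\F_2$, then $\A\cdot D^2w\ge0$.}

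\medskip
{\it Proof.} Write $M_k=D^2u_k$ for the derivative of $D^2u$ in $x_k$.
Differentiating (9) twice gives
$$p(w)_{kl}=a\cdot D^2u_{kl}+A''(M_k,M_l),\qquad
-q(w)_{kl}=b\cdot D^2u_{kl}+B''(M_k,M_l).$$
Contract the first identity with $b_{kl}$, the second with $a_{kl}$, and
subtract. The fourth derivatives of $u$ cancel:
$$b\cdot D^2p(w)+a\cdot D^2q(w)=
\sum_{k,l}b_{kl}A''(M_k,M_l)-\sum_{k,l}a_{kl}B''(M_k,M_l).\leqno(10)$$
The matrices $\bigl(A''(M_k,M_l)\bigr)$ and $\bigl(-B''(M_k,M_l)\bigr)$ are
nonnegative. So the right side of (10) is at least $\Gamma/\Lm$, where
$$\Gamma=\sum_kW''(M_k,M_k)\ge0 .$$
If $p$ is affine, the left side of (10) equals $\A\cdot D^2w$. This proves 3).

For a general $p$ we have $\A\nabla w=b\nabla p(w)+a\nabla q(w)$, and hence
$$\dv(\A\nabla w)=b\cdot D^2p(w)+a\cdot D^2q(w)
+\bigl\langle p'\dv b+q'\dv a,\nabla w\bigr\rangle .\leqno(11)$$
If $A$ and $B$ are affine, then $a,b$ are constant and (10) vanishes. This
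proves 1).

Let $F\in\F_1$ and consider a point where $w>0$. By (8),
$0\le A''\le K/w$ there, so
$$|\partial_ka|^2=|A''M_k|^2\le{K\over w}\,A''(M_k,M_k).$$
In the same way $|\partial_kb|^2\le-(K/w)B''(M_k,M_k)$. Summing over $k$, we
obtain
$$|\dv a|^2+|\dv b|^2\le nK\Gamma/w .$$
Now (10) and (11) give
$$\dv(\A\nabla w)\ge{\Gamma\over\Lm}
-\Bigl({nK\Gamma\over w}\Bigr)^{1/2}|\nabla w|
\ge-{nK\Lm\over4}\,{|\nabla w|^2\over w}.$$
For an integer $\ga\ge3$ we have everywhere
$$\dv(\A\nabla w^\ga)=\ga w^{\ga-2}
\bigl(w\dv(\A\nabla w)+(\ga-1)\langle\A\nabla w,\nabla w\rangle\bigr).$$
This vanishes where $w=0$. Where $w>0$ it is nonnegative as soon as
$\ga\ge1+nK\Lm^2/4$. $\square$

\medskip
Let $P$ and $e$ be given by Lemma 1. The function $u-P$ solves a linear
nondivergence equation with ellipticity constant $\Lm$. By Lin's estimate
([L]; see also [CC, Proposition 7.4]) there is $\vep=\vep(n,\Lm)>0$ such that
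$\|D^2(u-P)\|_{L^\vep(B_{3/4})}\le Ce$. Since $W$ is Lipschitz,
$$\|w-W(D^2P)\|_{L^\vep(B_{3/4})}\le Ce .\leqno(12)$$

We also need two standard facts about uniformly elliptic equations with
measurable coefficients, in divergence or nondivergence form. A nonnegative
subsolution is bounded on a smaller ball by its $L^s$ norm, for every $s>0$
([HL, Theorem 4.1], [GT, Theorem 9.20]). A nonnegative supersolution $v$ in
$B_{4r}$ satisfies the weak Harnack inequality
$$\Bigl({1\over|B_r|}\int_{B_r}v^{s}\Bigr)^{1/s}\le C\inf_{B_r}v\leqno(13)$$
for all sufficiently small $s>0$ ([GT, Theorems 8.18 and 9.22]).

\medskip
{\bf Corollary 3.} {\it The operators in $\F_0$ are regular, with constants
depending only on $n$ and $\Lm$.}

\medskip
{\it Proof.} By Proposition 1, $w-W(D^2P)$ solves a uniformly elliptic
equation in divergence form. By (12), local boundedness and the De
Giorgi--Nash theorem [GT, Theorem 8.22], its norm in $C^\beta(B_{1/2})$ is at
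most $Ce$, for some $\beta=\beta(n,\Lm)\in(0,1)$. The matrix $a$ is constant,
and
$$a\cdot D^2(u-P)=p(w)-p\bigl(W(D^2P)\bigr).$$
As $p$ is $1$-Lipschitz, the Schauder estimate gives
$\|u-P\|_{C^{2,\beta}(B_{1/4})}\le Ce$. Thus $E(u,r)\le Cr^\beta E(u,1)$ for
$r\le1/4$, which implies (D) 2). The Main Lemma completes the proof.
$\square$

\medskip
For the other two families, the next proposition shows that the right side of
the convex equation in (9) is close to a constant at most scales.

\medskip
{\bf Proposition 2.} {\it Let $F\in\F_1\cup\F_2$ and suppose that
$W(D^2P)\le K_1e$. Let $0<\theta\le1/8$ and $r_j=\theta^j$. There are real
numbers $c_j$ such that the quantities
$$\eta_j=\Bigl({1\over|B_{r_j}|}\int_{B_{r_j}}|p(w)-c_j|^n\Bigr)^{1/n}$$
satisfy
$$\Bigl(\sum_{j\ge1}\eta_j^\ell\Bigr)^{1/\ell}\le C(1+K_1)e,$$
where $\ell\ge1$ and $C$ depend only on $n,\Lm,K$.}

\medskip
{\it Proof.} Take $\ga$ from Proposition 1 if $F\in\F_1$, and $\ga=1$
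otherwise. In both cases $w^\ga$ is a nonnegative subsolution. Put
$m(r)=\sup_{B_r}w$. By (12) and the local bound with exponent $\vep/\ga$,
$$m_0:=m(1/2)\le C(1+K_1)e .\leqno(14)$$
Fix $s\in(0,1]$ so small that (13) holds and $\ga s\le n$. Put
$$c_j=p\bigl(m(4r_j)\bigr),\qquad d_j=m(4r_j)^\ga-m(r_j)^\ga,\qquad
\mu=m(4r_j)-w .$$
In $B_{4r_j}$ we have $0\le\mu\le m_0$, $|p(w)-c_j|\le\mu$ and
$\mu^\ga\le m(4r_j)^\ga-w^\ga$. The last function is a nonnegative
supersolution, and its infimum over $B_{r_j}$ is $d_j$. By (13),
$$\eta_j^n\le m_0^{n-\ga s}\,{1\over|B_{r_j}|}\int_{B_{r_j}}\mu^{\ga s}
\le Cm_0^{n-\ga s}d_j^{\,s}.$$
With $\ell=n/s$ this reads $\eta_j^\ell\le Cm_0^{\ell-\ga}d_j$. Since
$4r_{j+1}\le r_j$ and $4r_1\le1/2$, we have $\sum_jd_j\le m_0^\ga$. Hence
$\sum_j\eta_j^\ell\le Cm_0^\ell$, and (14) gives the result. $\square$

\section{Operators F and property (D)}

We now verify property (D) for the two remaining families and deduce the
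results of Section 1.

\medskip
{\bf Proposition 3.} {\it The families $\F_1$ and $\F_2$ have property
{\rm(D)}, with $\rho$ depending only on $n,\Lm,K$.}

\medskip
{\it Proof.} It remains to check (D) 2). By Corollary 3 and the Evans--Krylov
theorem, we can choose $C_0,\al_0$ such that all operators in $\F_0$, and all
convex or concave $\Lm$-elliptic operators, are $(C_0,\al_0)$-regular. Let
$\theta_0,\dl,R$ be the corresponding constants of Lemma 2. Let $u$ be a
bounded smooth solution in $B_1$, and take $P,e$ from Lemma 1. We may assume
$e>0$. Put $\omega=W(D^2P)$ and
$$K'=2K+4L,\qquad K_1=K'R^2/\dl .$$

{\it Case $1$: $\omega\ge K_1e$.} Consider the ball $|M-D^2P|\le\omega/K'$.
If $F\in\F_1$, then $W\ge\omega/2$ on this ball, because $W$ is
$2L$-Lipschitz. By (8), both $\|A''\|$ and $\|B''\|$ are at most $K'/\omega$
there. Let $G$ be obtained from (4) by replacing $A$ and $B$ with their
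affine tangent functions at $D^2P$. Then $G\in\F_0$.

If $F\in\F_2$, the same bound holds for one of $A$, $B$, and we replace only
that one by its affine tangent function. Since $p$ is affine, the resulting
operator $G$ is convex or concave.

In either case $G$ is $\Lm$-elliptic and $(C_0,\al_0)$-regular. The function
$(s,r)\mapsto s-p(s-r)$ is $1$-Lipschitz in each variable, and
$Re\le\omega/K'$. So Taylor's formula gives
$$|F(M)-G(M)|\le{K'\over\omega}R^2e^2\le\dl e\qquad
\hbox{for }|M-D^2P|\le Re .$$
By Lemma 2, $E(u,\theta_0)\le E(u,1)/2$.

\smallskip
{\it Case $2$: $\omega<K_1e$.} Fix $\theta\le1/8$ with
$C_0\theta^{\al_0}\le1/2$. Take $r_j,c_j,\eta_j$ from Proposition 2 and put
$E_j=E(u,r_j)$. Let $v_j$ be the viscosity solution of
$$A(D^2v_j)=c_j\ \hbox{ in }B_{r_j},\qquad v_j=u\ \hbox{ on }\partial B_{r_j}.$$
By (9) and the Alexandrov--Bakelman--Pucci estimate,
$|u-v_j|\le Cr_j^2\eta_j$ in $B_{r_j}$. The operator $A$ is convex, so
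$E(v_j,r_{j+1})\le E(v_j,r_j)/2$. It follows that
$$E_{j+1}\le E_j/2+C\eta_j .$$
Also $E_1\le\theta^{-2}e$. By Minkowski's inequality and Proposition 2, for
every $J$,
$$\Bigl(\sum_{j=1}^JE_j^\ell\Bigr)^{1/\ell}\le
2E_1+2C\Bigl(\sum_{j\ge1}\eta_j^\ell\Bigr)^{1/\ell}\le C_1e ,$$
where $C_1$ does not depend on $J$. Choose $J\ge(8C_1)^\ell$. Then
$E_j\le e/8=E(u,1)/2$ for some $j\le J$.

Thus (D) 2) holds with $\rho=\min(\theta_0,\theta^J)$. $\square$

\medskip
{\bf Proof of Theorems 1 and 2.} Mollify $A$, $B$ and $p$ at scale $\tau$
with nonnegative smooth kernels, using the same kernel for $A$ and $B$. This
preserves ellipticity, convexity, concavity and the inequalities
$W\ge0$, $0\le p'\le1$. An affine $p$ remains affine. The resulting operators
$F^\tau$ converge uniformly to $F$. By Proposition 3 and the Main Lemma, it
suffices to show that $F^\tau$ belongs to $\F_1$, respectively $\F_2$, for
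some $K=K(n,\Lm)$.

We have $|W^\tau-W|\le2L\tau$, and the Hessians of $A^\tau$ and $B^\tau$ are
bounded by $C/\tau$ everywhere. So the required conditions hold at every
matrix $M_0$ with $W(M_0)\le C_2\tau$, where $C_2=4L+2\Lm$. Suppose now that
$\omega:=W(M_0)>C_2\tau$. Then $W^\tau(M_0)\le2\omega$, and $W\ge\omega/2$
within distance $\tau$ of $M_0$.

In Theorem 1, the convex function $W=(W^2)^{1/2}$ is locally semiconcave on
$\{W>0\}$, hence locally $C^{1,1}$ there. Almost everywhere on this set,
$2WW''\le(W^2)''\le2\Lm$. Therefore $\|(W^\tau)''(M_0)\|\le2\Lm/\omega$, as
required.

In Theorem 2 we use $\tau\le\omega/(2\Lm)$. It shows that one of $A^\tau$,
$B^\tau$ has Hessian of norm at most $\Lm/\omega\le2\Lm/W^\tau(M_0)$ on the
ball of radius $\omega/(2\Lm)\ge W^\tau(M_0)/(4\Lm)$ about $M_0$. $\square$

\medskip
{\bf Proof of Corollary 1.} In case 1, let $\lm_1\ge\lm_2$ be the eigenvalues
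of the complex Hessian, so that $\Delta u=4(\lm_1+\lm_2)$. Put
$$N(D^2u)=4(\lm_1-\lm_2)=
4\bigl((u_{1\bar1}-u_{2\bar2})^2+4|u_{1\bar2}|^2\bigr)^{1/2}.$$
In case 2 put
$$N(M)=\Bigl({n\over n-1}\Bigr)^{1/2}\Bigl|M-{\tr M\over n}I\Bigr| .$$
In both cases $N$ is a seminorm whose square is a quadratic form,
$N(I)=0$, and $N(\xi\otimes\xi)=1$ for every unit vector $\xi$. Hence
$N(M)\le\tr M$ for $M\ge0$, and $N(M)\le\sqrt n\,|M|$ for all $M$.

By hypothesis, $F(M)$ is a function of $\tr M$ and $N(M)$. Adding a multiple
of $I$ to $M$ does not change $N(M)$. So by (2) there is a function $g$ on
$[0,\infty)$ such that $F(M)$ has the same sign as $\tr M-g(N(M))$.

We may assume $\Lm\ge2$. We claim that $g$ is Lipschitz with constant
$\kappa=1-\Lm^{-2}$. For $s\ge0$ choose $t_s$ with
$F(t_sI+s\,\xi\otimes\xi)=0$. Then $g(s)=nt_s+s$. If $s'>s$, then (2) gives
$t_{s'}<t_s$ and
$$\Lm^{-1}(s'-s)\le F(t_sI+s'\xi\otimes\xi)\le\Lm n(t_s-t_{s'}).$$
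Hence $g(s')-g(s)\le\kappa(s'-s)$. The same argument with $-\xi\otimes\xi$ in
place of $\xi\otimes\xi$ gives $g(s')-g(s)\ge-\kappa(s'-s)$.

Extend $g$ by $g(0)$ to negative arguments, and set
$$A=\tr+\,\kappa N,\qquad B=\tr-\,\kappa N,\qquad
p(s)={s\over2}+g\Bigl({s\over2\kappa}\Bigr).$$
Then $A$ is convex, $B$ is concave, and both are $\Lm^2$-elliptic. Moreover
$0\le p'\le1$, $W=2\kappa N\ge0$, and $W^2-4n|M|^2$ is concave. Since
$A-p(W)=\tr-\,g(N)$, Theorem 1 applies with $\Lm$ replaced by
$\max(\Lm^2,4n)$. $\square$

\medskip
{\bf Proof of Corollary 2.} The first operator is $(A+B)/2$, where
$$A=\tr M+2\max(M_{11},0),\qquad B=\tr M+2\min(M_{22},0).$$
Here $W\ge0$. If $\omega=W(M_0)>0$, then at $M_0$ either $M_{11}\ge\omega/4$
or $M_{22}\le-\omega/4$. Accordingly, $A$ or $B$ is linear within distance
$\omega/4$ of $M_0$, and Theorem 2 applies.

The second operator is
$$F=c_2\tr+\,(c_1-c_2)\lm_1+(c_3-c_2)\lm_3 .$$
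Recall that $\lm_1$ is convex and $\lm_3$ is concave. If
$(c_1-c_2)(c_3-c_2)\le0$, then $F$ is convex or concave and the
Evans--Krylov theorem applies. Otherwise, the condition $c_2<c_1+c_3$ allows
us to write $c_2=\beta_1+\beta_3$ with $\beta_i>\max(0,c_2-c_i)$. Then
$F=G_1+G_3$, where the operators
$$G_i=\beta_i\tr+\,(c_i-c_2)\lm_i,\qquad i=1,3,$$
are uniformly elliptic. One of them is convex and the other is concave.
Normalize them as
$${3G_i\over G_i(I)}=\tr+\,k_i(3\lm_i-\tr),\qquad
k_i={c_i-c_2\over G_i(I)},$$
and call the convex one $A$ and the concave one $B$. Then $F$ is a positive
multiple of a convex combination of $A$ and $B$. The function
$$W=|k_1|(3\lm_1-\tr)+|k_3|(\tr-\,3\lm_3)$$
is nonnegative and comparable to $\lm_1-\lm_3$. At any matrix $M_0$, one of
the gaps $\lm_1-\lm_2$, $\lm_2-\lm_3$ is at least $d=(\lm_1-\lm_3)/2$. If
$d>0$, the corresponding extreme eigenvalue is analytic within distance $d/4$
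of $M_0$, with second derivatives bounded by $C/d$. So Theorem 2 applies with
a suitable $\Lm$. $\square$

\medskip
{\bf Remark 1.} Part 1 of Corollary 1 is false in $\C^5$. Let $v$ be the
$C^{1,1}$ nonclassical solution of a Hessian equation in $\R^5$ from [NTV].
The complex Hessian of $4v({\rm Re}\,z)$ is $D^2v$, so this function solves
the complex Hessian equation defined by the same function of the eigenvalues.

\medskip
{\bf Remark 2.} We have proved (6) for all the equations $F(D^2u)=c$, and (6)
is unchanged when a quadratic polynomial is added to $u$. This is the
hypothesis on the frozen equation in Caffarelli's Schauder theorem
[CC, Theorem 8.1]. That theorem therefore gives local $C^{2,\beta}$
regularity for $F(D^2u)=\psi\in C^\beta$, $0<\beta<\al$, for the operators
considered here.

It also applies on a Hermitian surface. Let $f$ be a symmetric function on
$\R^2$ whose partial derivatives lie between two positive constants. Let the
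metric, a real $(1,1)$-form $\chi$ and a function $\psi$ be of class
$C^\beta$. Then every viscosity solution of
$$f\bigl(\lm(\chi+i\partial\bar\partial u)\bigr)=\psi$$
is locally $C^{2,\beta}$ for small $\beta>0$. No concavity of $f$ is needed.

\bigskip\bigskip
\centerline{REFERENCES}
\bigskip

[BOS] A. Bhattacharya, G. Orriols, A. Skorobogatova; {\it Sharp partial
regularity of Hamiltonian stationary and special Lagrangian graphs},
arXiv:2608.27324.

\medskip
[CaC] X. Cabr\'e, L. Caffarelli; {\it Interior $C^{2,\al}$ regularity theory
for a class of nonconvex fully nonlinear elliptic equations}, J. Math. Pures
Appl. 82 (2003), 573--612.

\medskip
[CC] L. Caffarelli, X. Cabr\'e; {\it Fully Nonlinear Elliptic Equations},
Amer. Math. Soc., Providence, R.I., 1995.

\medskip
[CY] L. Caffarelli, Y. Yuan; {\it A priori estimates for solutions of fully
nonlinear equations with convex level set}, Indiana Univ. Math. J. 49 (2000),
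681--695.

\medskip
[Ch1] B. Chu; {\it Nirenberg's theorem and singular solutions from traceless
symmetric matrices}, arXiv:2609.25416.

\medskip
[Ch2] B. Chu; {\it Singular solutions from simple Euclidean Jordan algebras},
arXiv:2611.04378.

\medskip
[Co] T. Collins; {\it $C^{2,\al}$ estimates for nonlinear elliptic equations
of twisted type}, Calc. Var. Partial Differential Equations 55 (2016),
Art. 6.

\medskip
[CIL] M.G. Crandall, H. Ishii, P.-L. Lions; {\it User's guide to viscosity
solutions of second order partial differential equations}, Bull. Amer. Math.
Soc. 27 (1992), 1--67.

\medskip
[E] L.C. Evans; {\it Classical solutions of fully nonlinear, convex,
second-order elliptic equations}, Comm. Pure Appl. Math. 35 (1982), 333--363.

\medskip
[GT] D. Gilbarg, N. Trudinger; {\it Elliptic Partial Differential Equations
of Second Order}, 2nd ed., Springer, Berlin, 1983.

\medskip
[HL] Q. Han, F.-H. Lin; {\it Elliptic Partial Differential Equations},
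Courant Lecture Notes 1, 2nd ed., Amer. Math. Soc., Providence, R.I., 2011.

\medskip
[K] N.V. Krylov; {\it Nonlinear Elliptic and Parabolic Equations of the
Second Order}, Reidel, Dordrecht, 1987.

\medskip
[L] F.-H. Lin; {\it Second derivative $L^p$-estimates for elliptic equations
of nondivergent type}, Proc. Amer. Math. Soc. 96 (1986), 447--451.

\medskip
[NTV] N. Nadirashvili, V. Tkachev, S. Vl\u adu\c t; {\it A non-classical
solution to a Hessian equation from Cartan isoparametric cubic}, Adv. Math.
231 (2012), 1589--1597.

\medskip
[NV] N. Nadirashvili, S. Vl\u adu\c t; {\it Nonclassical solutions of fully
nonlinear elliptic equations}, Geom. Funct. Anal. 17 (2007), 1283--1296.

\medskip
[N] L. Nirenberg; {\it On nonlinear elliptic partial differential equations
and H\"older continuity}, Comm. Pure Appl. Math. 6 (1953), 103--156.

\medskip
[SW] J. Streets, M. Warren; {\it Evans--Krylov estimates for a nonconvex
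Monge--Amp\`ere equation}, Math. Ann. 365 (2016), 805--834.

\end{document}
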